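\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Bt}{\widetilde{\mathrm{B}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\temp}{\mathrm{temp}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\Sen}{\mathrm{Sen}}
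\newcommand{\dif}{\mathrm{dif}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\spe}{\mathrm{sp}}

\begin{document}
\title[Lubin-Tate theory without analyticity]{Lubin-Tate theory without
analyticity and overconvergent Hilbert modular forms of arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\neq\Q_p$ be a finite extension of $\Q_p$. We enlarge the one variable
Lubin-Tate Robba ring by allowing singularities near the zeros of
$[K:\Q_p]-1$ explicit power series. Over the bounded elements of this ring,
\'etale $K$-analytic $(\varphi_q,\Gamma_K)$-modules classify all $p$-adic
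representations of $\Gal(\overline K/K)$, whether $K$-analytic or not. We
extend Berger's dictionary to these modules, and show that Lubin-Tate and
cyclotomic triangulinity agree in every dimension. It follows that every finite
slope overconvergent Hilbert eigenform has a Lubin-Tate triangulation. This
removes the analyticity hypothesis from theorems of Berger, Porat and Poyeton.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$. By a theorem of Kisin \cite{Ki03}, the Galois representation
of a finite slope overconvergent elliptic eigenform has a crystalline period at
$p$. Colmez \cite{Co08} recognized that such a period amounts to a
triangulation of the associated $(\varphi,\Gamma)$-module. This translation
rests on two facts about the cyclotomic tower. Every representation is
overconvergent \cite{CC98}, and its $p$-adic Hodge theory can be read from its
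overconvergent $(\varphi,\Gamma)$-module through Berger's dictionary
\cite{Be02}.

For a finite extension $K\neq\Q_p$ of $\Q_p$, one would like to use a
Lubin-Tate tower, with group $\Gamma_K\cong\cO_K^\times$. Every representation
$V$ of $G_K$ has an \'etale $(\varphi_q,\Gamma_K)$-module $\D_K(V)$ over a
field $\B_K$ of Laurent series \cite{KR09}, but this module need not be
overconvergent \cite{FX13}. Call $V$ \emph{$K$-analytic} if
$\C_p\otimes_{K,\tau}V$ is trivial for all embeddings $\tau\neq\Id$. Berger
\cite{Be16} proved that these representations correspond exactly to the \'etale
$K$-analytic $(\varphi_q,\Gamma_K)$-modules over the Robba ring. Every other
overconvergent representation is a quotient of the tensor product of one of
them with a representation of $\Gamma_K$ \cite{BF17}.

For $K$-analytic representations, Porat \cite[Theorems A, B, C]{Po20}
established the dictionary, compared Lubin-Tate and cyclotomic triangulinity in
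dimension $2$, and deduced triangulations for Hilbert eigenforms which are
analytic up to a twist. Poyeton's work \cite{Poy23} extends the comparison to
$K$-analytic representations of any dimension. For Hilbert eigenforms the
hypothesis is severe, as it forces the weights at the chosen place to be
$(k,1,\dots,1)$. Porat suggests that general forms might be reached with
multivariable Robba rings. The existing overconvergent theories for
non-analytic representations do use several variables or perfectoid
coefficients. See \cite{Be13} for crystalline representations,
\cite{Be16,Po24} for modules of pro-analytic vectors, and \cite{Du26}.

In this article we remove the analyticity hypothesis from all three of Porat's
theorems, while keeping a single variable and a $K$-analytic action of
$\Gamma_K$. Let $\cF$ be the Lubin-Tate group, with coordinate $u$. If an
embedding $\tau$ of $K$ acts on the residue field by $a\mapsto a^{p_\tau}$,
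where $p_\tau<q$ is a power of $p$, put
\[
\ell_\tau(u)=\log_{\cF}^{\tau}(u^{p_\tau}).
\]
These series are quasi-logarithms of $\cF$, as in \cite{Ka81}. Let
$\B_K^\ddagger$ be the ring of bounded analytic functions on
\[
\{\,|u|<1:\ |\ell_\tau(u)|\geq R\text{ for all }\tau\neq\Id\,\}
\]
for some $R$. Near $|u|=1$ this region is an annulus with infinitely many
holes. The ring $\B_K^\ddagger$ contains the usual overconvergent field
$\B_K^\dagger$. We construct a homomorphism
$\spe:\B_K^\ddagger\to\B_K$ which extends the inclusion of $\B_K^\dagger$ and
kills $1/\ell_\tau$. Our main result is the following (see Theorems
\ref{thm:equiv} and \ref{thm:dict}).

\begin{thmA}
1. Base change along $\spe$ is an equivalence from \'etale $K$-analytic
$(\varphi_q,\Gamma_K)$-modules over $\B_K^\ddagger$ to \'etale
$(\varphi_q,\Gamma_K)$-modules over $\B_K$. Thus every representation $V$ of
$G_K$ has a canonical $K$-analytic module $\D_K^\ddagger(V)$.

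2. For every $V$ and every $*\in\{\Sen,\dif,\dR,\cris,\st\}$, there is a
natural isomorphism
\[
\D_{*,K}(V)\cong\D_{*,K}\big(\D_K^\ddagger(V)\big).
\]
\end{thmA}

Here $\D_{\cris,K}(V)=(\B_\cris\otimes_{K_0}V)^{G_K}$, and similarly for
$\st$. On the right hand side, these two functors use the ring
$\B^\ddagger_{\temp,K}$ of functions of tempered growth. The Hodge filtration
at $\tau\neq\Id$ is given by the growth of a period along the holes of
$\ell_\tau$ (Proposition \ref{prop:fil}). None of the families of holes can be
omitted: the holes of $\ell_\tau$ can be filled in for $V$ exactly when
$\C_p\otimes_{K,\tau}V$ is trivial (Theorem \ref{thm:holes}). Filling in all of
them gives back Berger's theorem.

Every continuous character $\delta$ of $K^\times$ defines an explicit
$K$-analytic module $\B^\ddagger_{\temp,K}(\delta)$ of rank $1$. We call $V$
Lubin-Tate trianguline if
$\D^\ddagger_{\temp,K}(V)=\B^\ddagger_{\temp,K}\otimes\D_K^\ddagger(V)$ is a
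successive extension of such modules. Theorem \ref{thm:tri} proves the next
statement and also compares the parameters.

\begin{thmB}
A representation of $G_K$, of any dimension and with any Sen weights, is
Lubin-Tate trianguline if and only if it is cyclotomic trianguline.
\end{thmB}

Now let $f$ be a finite slope overconvergent cuspidal Hilbert eigenform over a
totally real field $F$, and let $K=F_v$ for a place $v\mid p$. Let $(k_\tau)$ be
the weights of $f$ at $v$, let $k=k_\Id$, and let $\alpha_v$ be the normalized
$U_v$-eigenvalue. Let $V_f$ be the twist of $\rho_f^\vee|_{G_K}$ recalled in
\S\ref{sec:hilbert}. Write $x$ for the inclusion character of $K^\times$ and
$\mu_\alpha$ for the unramified character with $\mu_\alpha(\pi)=\alpha$. The
following is contained in Theorem \ref{thm:hilbert}.

\begin{thmC}
For every such $f$ there is an exact sequence
\[
0\to\B^\ddagger_{\temp,K}(\delta_1)\to\D^\ddagger_{\temp,K}(V_f)\to
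\B^\ddagger_{\temp,K}(\delta_1^{-1}\det V_f)\to0,
\qquad\delta_1=\mu_{\alpha_v}x^{-i},
\]
with $i\in\{0,k-1\}$. If $k\notin\Z_{\geq2}$ or $\val_\pi(\alpha_v)<k-1$, then
$i=0$. If $k\in\Z_{\geq2}$ and $V_f$ is not de Rham at $\Id$, then $i=k-1$.
\end{thmC}

Let us describe the proof of Theorem A. The conjugates $t_\tau$ of the
Lubin-Tate period are not $K$-analytic vectors, but $t_\tau-\ell_\tau$ is
bounded. Hence $\ell_\tau/t_\tau$ is close to $1$ away from the holes.
Substituting these ratios in the orbit map of a $\Q_p$-analytic vector gives a
$K$-analytic vector. This is a multiplicative form of the Taylor series method
of \cite{BC16,Be16}. The idea of recognizing $K$-analytic vectors at torsion
points also comes from \cite[\S4]{Be16}, and we follow \cite{Po20} in using it
to descend $\Gamma_K$-invariants. The other ingredient is a Schwarz lemma for
the holes, which holds because they are cut out by Eisenstein polynomials. It
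gives the map $\spe$, and it shows that tempered invariant sections have no
essential singularities.

We do not address the modularity and classicality questions raised in the
introduction of \cite{Po20}.

\subsection{Structure of the article}
In \S\ref{sec:big} we describe the big period rings as rings of functions on a
tower of discs. The new rings and the Schwarz lemma are in \S\ref{sec:holes}.
The two parts of Theorem A are proved in \S\ref{sec:modules} and
\S\ref{sec:dict}. Theorem B is proved in \S\ref{sec:tri} and Theorem C in
\S\ref{sec:hilbert}.

\subsection{Notations and conventions}
Throughout, $K\neq\Q_p$ has uniformizer $\pi$, residue cardinality $q$ and
maximal unramified subfield $K_0$. We fix a finite extension $E\subset\C_p$ of
$K$ containing all conjugates of $K$. Let $\Sigma$ be the set of embeddings
$K\to E$, and let $\Sigma'=\Sigma\setminus\{\Id\}$. Representations are
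continuous, finite dimensional and $E$-linear. The cyclotomic character has
weight $1$.

The coordinate on $\cF$ is chosen so that $[\pi](T)=\pi T+T^q$. The polynomial
$Q_n=[\pi^n](T)/[\pi^{n-1}](T)$ is Eisenstein, its roots have absolute value
$\rho_n=|\pi|^{1/(q^{n-1}(q-1))}$, and $\log_\cF(T)=T\prod_{n\geq1}Q_n/\pi$.
We put $K_n=K(\cF[\pi^n])$, $K_\infty=\bigcup K_n$, $H=\Gal(\overline
K/K_\infty)$ and $\Gamma_n=\Gal(K_\infty/K_n)$. We abbreviate $\Gamma_K$,
$\varphi_q$ and the Lubin-Tate character to $\Gamma$, $\varphi$ and $\chi$. The
absolute Frobenius is $\varphi_p$.

The symbols $\B_K,\B_K^\dagger,\Bt_K,\Bt_K^\dagger,\Bt^\dagger_{\rig,K}$ denote
the usual period rings of the tower $K_\infty$ (see \cite{Be16,Po20}),
\emph{tensored with $E$ over $K$}. They contain an element $u$ with
$\varphi(u)=[\pi](u)$ and $g(u)=[\chi(g)](u)$. We put $t_K=\log_\cF(u)$. The
$p$-adic logarithm and the embedding $\B_\st\subset\B_\dR$ are normalized by
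$\log p=0$. Bases are row vectors, and the norm of a matrix is the maximum of
the norms of its entries.

\section{Big period rings and $K$-analytic vectors}\label{sec:big}

\subsection{The rings $\Ot(U)$}
Let $\mathbf D$ be the open unit disc over $E$, with coordinate $u$. We call an
affinoid $U\subset\mathbf D$ \emph{thick} if each of its components over $\C_p$
is a closed disc minus finitely many open discs, all of radius at least
$\rho_1$. ``Connected'' will mean geometrically connected. Let $\widetilde U$ be
the set of sequences $z=(z_0,z_1,\dots)$ with $z_0\in U(\C_p)$ and
$[\pi](z_{m+1})=z_m$, and put $u_m(z)=z_m$. The ring
$\cO_m(U)=\cO([\pi^m]^{-1}U)$, in the coordinate $u_m$, is a ring of functions
on $\widetilde U$. Let $\Ot(U)$ be the completion of $\bigcup_m\cO_m(U)$ for the
supremum norm $\|\cdot\|_U$. For an increasing union of thick affinoids we take
the inverse limit of these rings.

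The monomials $\prod_{j=1}^m u_j^{i_j}$ with $0\leq i_j<q$ form a basis
$\mathcal B_m$ of $\cO_K[u_m]$ over $\cO_K[u]$, hence of $\cO_m(U)$ over
$\cO(U)$. Let $\mathcal B=\bigcup_m\mathcal B_m$.

\begin{lem}\label{lem:basis}
Let $U$ be thick. Every $f\in\Ot(U)$ is uniquely a sum
$\sum_{b\in\mathcal B}f_bb$ with $f_b\in\cO(U)$ tending to $0$, and
\[
\rho_1\max_b\|f_b\|_U\leq\|f\|_U\leq\max_b\|f_b\|_U.
\]
\end{lem}

\begin{proof}
It is enough to prove the first inequality for $f\in\cO_m(U)$. The norm of
$\cO(U)$ is attained at Gauss points $\xi$ of discs of radius $r\geq\rho_1$.
Let $z_0$ be a centre of such a disc, let $[\pi^m](z_m)=z_0$ and $v=u_m-z_m$,
and let $\xi_m$ be the Gauss point of $|v|\leq r^{1/q^m}$. The roots of
$[\pi^m](u_m)-z_0$ are at distance at most $\rho_m<r^{1/q^m}$ from $z_m$. Hence
$|(u-z_0)/v^{q^m}-1|<1$ at $\xi_m$. The monomials $(u-z_0)^av^i$, with $a\geq0$
and $0\leq i<q^m$, are therefore orthogonal at $\xi_m$. So $\xi_m$ lies over
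$\xi$, and if $f=\sum h_i(u)v^i$ then $|f(\xi_m)|\geq r\max|h_i(\xi)|$. Finally,
$(v^i)$ and $\mathcal B_m$ are two bases of $\cO_{\C_p}[u_m]$ over
$\cO_{\C_p}[u]$, so $\max|h_i(\xi)|=\max|f_b(\xi)|$.
\end{proof}

We write $\pr(f)=f_1$. This is an $\cO(U)$-linear projection onto $\cO(U)$, of
norm at most $\rho_1^{-1}$, and it commutes with restriction. It is not
$\Gamma$-equivariant.

The rule $\varphi(u_m)=[\pi](u_m)$ defines an isometric isomorphism
$\Ot(U)\to\Ot([\pi]^{-1}U)$. If $U$ is $\Gamma$-stable, then $\Gamma$ acts
isometrically by $g(u_m)=[\chi(g)](u_m)$. The action on $\cO_m(U)$ is locally
$K$-analytic, because $[a](u)=u\oplus_\cF\exp_\cF((a-1)t_K)$ on $U$ for $a$
close to $1$.

Let $A$ be a closed annulus centred at $0$, of inner radius at least $\rho_2$.
Then $u_m\mapsto\varphi^{-m}(u)$ identifies $\Ot(A)$ with the ring $\Bt_K^I$ of
\cite[\S3]{Be16} for the corresponding interval $I$. Indeed, the valuation of
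$\Bt_K^I$ induces the supremum norm on each $\cO_m(A)$. The union of these rings
is dense, since the tilt of $\widehat K_\infty$ is the completed perfection of
$\mathbb F_q(\!(\overline u)\!)$. Thus
$\Bt^\dagger_{\rig,K}=\bigcup_n\Ot(\rho_n\leq|u|<1)$. Its subring of bounded
elements is $\Bt_K^\dagger$ \cite[\S5.2]{KL15}.

\subsection{$K$-analytic vectors}
A vector $w$ in a Banach representation of $\Gamma$ is \emph{$K$-analytic on
$\Gamma_m$} if $g(w)=\sum_iw_i(\chi(g)-1)^i$ for $g\in\Gamma_m$, with
$\pi^{mi}w_i\to0$.

Let $U$ be thick and $\Gamma$-stable, and suppose that it contains the roots of
$Q_n$, where $n\geq2$. By Lemma \ref{lem:basis}, the quotient
$\Ot(U)/Q_n^k=\widehat\bigoplus_b(E[u]/Q_n^k)b$ does not depend on $U$. The
usual map $\iota_n=\iota_0\circ\varphi^{-n}$ induces an isomorphism
\begin{equation}\label{eq:iota}
\Ot(U)/Q_n^k\cong E\otimes_K(\B_\dR^+/t_K^k)^H.
\end{equation}
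For $k=1$ this holds because $\cO_K[u_m]/Q_n(u)=\cO_{K_{n+m}}$. The general case
follows by induction, since $\iota_n(Q_n)$ generates $\Fil^1\B_\dR^+$. The
locally $K$-analytic vectors of the right hand side are
$E\otimes_KK_\infty[t_K]/t_K^k$, by \cite[Proposition 2.6]{Po20}.

\begin{lem}\label{lem:level}
Suppose also that $U$ is connected. Then $f\in\Ot(U)$ lies in $\cO_m(U)$ if and
only if, for every $k$, its image in $\Ot(U)/Q_n^k$ is $K$-analytic on
$\Gamma_{n+m}$.
\end{lem}

\begin{proof}
The orbit map of $\sum a_it_K^i$, with $a_i\in E\otimes_KK_\infty$, agrees near
$1$ with the polynomial $\sum a_i\chi(g)^it_K^i$. So it is $K$-analytic on
$\Gamma_{n+m}$ exactly when all $a_i$ lie in $E\otimes_KK_{n+m}$. These elements
form the image $E[u_m]/Q_{n+m}(u_m)^k$ of $\cO_m(U)$. The condition of the lemma
therefore says that each $f_b$ with $b\notin\mathcal B_m$ is divisible by all
powers of $Q_n$. As $U$ is connected, this means $f_b=0$.
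\end{proof}

\subsection{The periods $t_\tau$}
Let $\tau\in\Sigma$ and $p_\tau=p^j$. As in \cite{Be16}, let $y_\tau$ and
$t_\tau=\log_\cF^\tau(y_\tau)$ be the images of $u$ and $t_K$ under
$\tau\otimes\varphi_p^j$. Note that $t_\Id=\ell_\Id=t_K$. Put
$t'=\prod_{\tau\in\Sigma'}t_\tau$. Let $A_{\tau,n}$ be the circle
$|u|^{p_\tau}=\rho_n$, and let $\iota_{\tau,n}=\iota_n\circ\varphi_p^{-j}$.

\begin{lem}\label{lem:periods}
1. We have $g(t_\tau)=\tau(\chi(g))t_\tau$ and $\varphi(t_\tau)=\tau(\pi)t_\tau$.
There is a constant $C_0$ with $\|t_\tau-\ell_\tau\|_{\mathbf D}\leq C_0$.

2. The product $t_Kt'$ is Fontaine's $t$ times a unit of
$E\otimes_{K_0}\widehat{\Q_p^{\mathrm{nr}}}$.

3. For $n\gg0$, the map $\iota_{\tau,n}$ induces isomorphisms
$\Ot(A_{\tau,n})/t_\tau^k\cong E\otimes_{\tau,K}(\B_\dR^+/t_K^k)^H$. In these
rings $t_\sigma$ is invertible for all $\sigma\neq\tau$.
\end{lem}

\begin{proof}
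The two identities follow from the case $\tau=\Id$. The element $y_\tau$ is
integral and congruent to $u^{p_\tau}$ modulo a uniformizer $\pi_E$ of $E$. So
$t_\tau-\ell_\tau$ is the value of $\log_\cF^\tau$ at an element of norm at most
$|\pi_E|$. This proves (1).

The character $\mathrm N_{K/\Q_p}\circ\chi$ is an unramified twist of the
cyclotomic character. If $\omega\in W(\overline{\mathbb F}_p)^\times$ is a period
of this twist, then $t_Kt'/\omega t$ lies in
$(E\otimes_{K_0}\B_{\max})^{G_K}=E$. It is nonzero by (1), which proves (2).

The isomorphism in (3) is obtained from \eqref{eq:iota} by transport along
$\tau\otimes\varphi_p^j$. Both $t$ and $t_\tau$ are sent to generators of
$\Fil^1$, so (2) shows that the other $t_\sigma$ are sent to units.
\end{proof}

\section{The Lubin-Tate disc with holes}\label{sec:holes}

\subsection{The rings $\B^\ddagger_K$, $\B^\ddagger_{\temp,K}$ and
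$\B^\ddagger_{\rig,K}$}
The Gauss norm of $\log_\cF$ at radius $\rho_s$ is $R_s=\rho_1|\pi|^{1-s}$. We
always take $s$ large, and in particular $R_s>C_0$. For $m>s$ put
\[
P_{\tau,m}(u)=Q_m^\tau(u^{p_\tau}),\qquad
\mathcal H_{\tau,m}=\{|P_{\tau,m}|<|\pi|^{m-s+1}\}\subset A_{\tau,m}.
\]
The polynomial $P_{\tau,m}$ is Eisenstein over $\tau(K)$, and
$|P_{\tau,m}|\geq|\pi|$ outside $A_{\tau,m}$.

\begin{lem}\label{lem:geom}
There is an integer $c\geq1$ such that the following hold for all large $s$ and
all $\tau\in\Sigma$.

1. In the region $|u|\geq\rho_{s+c}$, the set $\{|\ell_\tau|<R_s\}$ is the union
of the $\mathcal H_{\tau,m}$ with $m\geq s+c$. Each of these is a finite union
of open discs with radii in $[\rho_s,\rho_{s+1}]$.

2. If $m\geq s+c$, $z\in A_{\tau,m}$ and $|\ell_\tau(z)|\leq R_s$, then
$|\ell_\sigma(z)|>R_s$ for all $\sigma\neq\tau$.

3. We have $|\ell_\tau([a](z))-\tau(a)\ell_\tau(z)|\leq C_0$ for $a\in\cO_K$ and
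$z\in\mathbf D$.
\end{lem}

\begin{proof}
On the circle $|T|=\rho_m$ we have
$|\log_\cF^\tau(T)|=\rho_1|\pi|^{-m}|Q_m^\tau(T)|$. Off these circles,
$|\log^\tau_\cF(T)|$ is the Gauss norm. This gives the first claim of (1). The
homomorphism $\log^\tau_\cF$ maps $\{|T|<\rho_s\}$ onto $\{|T|<R_s\}$. So
$\{|\log^\tau_\cF|<R_s\}$ is the union of the open discs of radius $\rho_s$
around the torsion points. The map $u\mapsto u^{p_\tau}$ sends a disc of radius
$r$ onto one of radius between $r^{p_\tau}$ and $r$, and the second claim
follows.

By Lemma \ref{lem:periods}(3), $\max(|t_\tau|,|t_\sigma|)$ is bounded below on
$\widetilde A_{\tau,n}$ for a fixed large $n$. Applying powers of $\varphi$, it
is at least a positive constant times $|\pi|^{-m}$ on $\widetilde A_{\tau,m}$.
Together with Lemma \ref{lem:periods}(1), this gives (2). Part (3) also follows
from Lemma \ref{lem:periods}(1).
\end{proof}

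For $n\geq s+c$, let $A_n=\{\rho_n\leq|u|\leq\rho_{n+1}\}$ and
\[
X_s=\{\rho_{s+c}\leq|u|<1,\ |\ell_\tau|\geq R_s\text{ for all }
\tau\in\Sigma'\},\qquad U_{s,n}=X_s\cap A_n.
\]
By the lemma, $U_{s,n}$ is thick, connected and $\Gamma$-stable, and
$[\pi]^{-1}U_{s,n}=U_{s+1,n+1}$. Part (2) with $\tau=\Id$ shows that it contains
the roots of $Q_n$ and $Q_{n+1}$. It also contains the Gauss points of the two
boundary circles of $A_n$. As this holds at every level of the tower, the
restriction $\Ot(A_n)\to\Ot(U_{s,n})$ is an isometry.

\begin{defn}
Let $\B^\ddagger_{\rig,K}=\bigcup_s\cO(X_s)$. Let $\B_K^\ddagger$ be the subring
of functions which are bounded on some $X_s$. Let $\B^\ddagger_{\temp,K}$ be the
subring of \emph{tempered} functions, meaning that $\|f\|_{U_{s,n}}=O(C^n)$ for
some $s$ and $C$. Replacing $\cO$ by $\Ot$ defines $\Bt^\ddagger_{\rig,K}$,
$\Bt_K^\ddagger$ and $\Bt^\ddagger_{\temp,K}$.
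\end{defn}

The $X_s$ are cofinal with the regions of the introduction. All six rings are
stable under $\varphi$ and $\Gamma$.

\subsection{A Schwarz lemma}

\begin{prop}\label{prop:schwarz}
Let $s\leq s'$ and $n\geq s'+c$, and let $A$ be $A_n$ or $\{\rho_n\leq|u|<1\}$.
There is a linear map $f\mapsto f^\hol$ from the bounded elements of
$\Ot(X_s\cap A)$ to those of $\Ot(A)$ such that
\[
\|f-f^\hol\|_{X_{s'}\cap A}\leq C_1|\pi|^{s'-s}\|f\|_{X_s\cap A},
\]
where $C_1$ depends only on $K$ and $E$. It sends $\cO(X_s\cap A)$ to $\cO(A)$.
It sends bounded sequences which tend to $0$ on every affinoid to sequences of
the same kind.
\end{prop}

\begin{proof}
By Lemma \ref{lem:basis} we may work coefficient by coefficient, so let
$f\in\cO(X_s\cap A)$. The sets $\mathcal H_{\tau,m}$ contained in $A$ are
disjoint, by Lemma \ref{lem:geom}(2). Let $f_{\tau,m}$ be the polar part of $f$
along $\mathcal H_{\tau,m}$ in the Mittag-Leffler decomposition
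\cite[\S2.2]{FvdP04}. It is analytic on $\mathbb P^1\setminus\mathcal
H_{\tau,m}$, vanishes at $\infty$, and has norm at most $\|f\|$. By uniqueness
it is defined over $E$. Put $w=\tau(\pi)^{m-s+1}/P_{\tau,m}(u)$. We claim that
\begin{equation}\label{eq:polar}
|f_{\tau,m}(z)|\leq C\|f\|\,|w(z)|\qquad
(|z|\leq1,\ z\notin\mathcal H_{\tau,m}),
\end{equation}
with $C$ depending only on $K$ and $E$.

Expanding in a basis of $E$ over $L=\tau(K)$ changes norms by a bounded factor,
as one sees by taking traces. So we may assume that $f_{\tau,m}$ is defined over
$L$. Let $N=\deg P_{\tau,m}$, and write $f_{\tau,m}=\sum_{i<N}u^ih_i(w)$ with
$h_i$ analytic on $0<|w|\leq1$. Over the Gauss points of small circles we have
$|u|>1$, and the $u^i$ are orthogonal. As $f_{\tau,m}(\infty)=0$, this gives
$h_i\in wL\langle w\rangle$. The completed residue field at the Gauss point of
$|w|=1$ is discretely valued, with uniformizer $\tau(\pi)$. Over this field $u$
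is a root of $P_{\tau,m}(T)-\tau(\pi)^{m-s+1}/w$, which is Eisenstein because
$m>s$. Hence
\[
\|f_{\tau,m}\|\geq\max_i|\pi|^{i/N}\|h_i\|\geq|\pi|\max_i\|h_i\|.
\]
Since $|h_i(w)|\leq\|h_i\|\,|w|$, this proves \eqref{eq:polar}.

Outside $A_{\tau,m}$ we have $|w|\leq|\pi|^{m-s}$. So $\sum f_{\tau,m}$ converges
on every affinoid, uniformly for $f$ in a bounded set. The function
$f^\hol=f-\sum f_{\tau,m}$ extends to $A$ and has norm at most $\|f\|$. On
$X_{s'}$ we have $|w|\leq|\pi|^{s'-s}$, which gives the inequality. The last
assertion follows from the uniform convergence, because each $f_{\tau,m}$ is
bounded by the norm of $f$ on a single affinoid.
\end{proof}

Put $|f|_\infty=\lim_s\|f\|_{X_s}$ for $f\in\Bt_K^\ddagger$. This seminorm is
invariant under $\varphi$ and $\Gamma$. On the fields $\B_K^\dagger$ and
$\Bt_K^\dagger$ it is the $p$-adic absolute value, for which their completions
are $\B_K$ and $\Bt_K$.

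\begin{cor}\label{cor:sp}
The separated completions of $\B_K^\ddagger$ and $\Bt_K^\ddagger$ for
$|\cdot|_\infty$ are $\B_K$ and $\Bt_K$. Let $\spe$ denote the completion maps.
An element $f$ is a unit if and only if $\spe(f)\neq0$. If $|f|_\infty\leq1$,
there is an $a$ such that $\|f\|_{X_s}\leq\rho_s^{-a}$ for all large $s$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:schwarz}, $\B_K^\dagger$ is dense in $\B_K^\ddagger$
and $\Bt_K^\dagger$ is dense in $\Bt_K^\ddagger$. If $\spe(f)\neq0$, then
$f=f_0(1+h)$ with $f_0\neq0$ in the dense subfield and $|h|_\infty<1$, so $f$ is
a unit. If $|f|_\infty\leq1$, reduction modulo $\pi_E$ shows that
$|f-u^{-a}h|_\infty<1$ for some $a\geq0$ and some $h$ with
$\|h\|_{\mathbf D}\leq1$. This gives the last claim.
\end{proof}

\section{Lubin-Tate $(\varphi_q,\Gamma_K)$-modules}\label{sec:modules}

\subsection{$K$-analytic modules}
\begin{defn}
Let $R$ be $\B_K^\ddagger$, $\B^\ddagger_{\temp,K}$ or $\B^\ddagger_{\rig,K}$. A
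\emph{$(\varphi,\Gamma)$-module} over $R$ is a finite free module $D$ with
commuting semilinear actions of $\varphi$ and $\Gamma$, such that
$\Mat(\varphi)$ is invertible and all the matrices $\Mat(g)$ are defined on one
$X_s$. If $R=\B_K^\ddagger$, we ask that they be uniformly bounded there. The
module is \emph{$K$-analytic} if, for large $s$, the map $g\mapsto\Mat(g)$ is
locally $K$-analytic on every $U_{s,n}$. A module over $\B_K^\ddagger$ is
\emph{\'etale} if $\B_K\otimes_\spe D$ is \'etale.
\end{defn}

These conditions do not depend on the basis, and they are stable under tensor
products and duals. If $D$ is $K$-analytic over $\B_K^\ddagger$, the action of
$\Gamma$ on $\B_K\otimes D$ is continuous for the weak topology, by Proposition
\ref{prop:schwarz}. By Corollary \ref{cor:sp}, $D$ is \'etale if and only if it
has a basis with $|\Mat(\varphi)^{\pm1}|_\infty\leq1$.

\begin{lem}\label{lem:descent}
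Let $D$ be $K$-analytic over $\B^\ddagger_{\rig,K}$. Then $D^\Gamma$ is finite
dimensional, and $(\Bt^\ddagger_{\rig,K}\otimes D)^\Gamma=D^\Gamma$.
\end{lem}

\begin{proof}
An invariant meromorphic function on $X_s$ has derivative zero, so it is
constant. Hence $\dim_ED^\Gamma$ is at most the rank of $D$, and the injective
map $\varphi$ is bijective on $D^\Gamma$.

Let $y$ be an invariant element defined over $\Ot(X_s)$, and fix $n\geq s+c$.
Using the span of a basis over $\cO(X_s)$, form the finite dimensional
representation $D/Q_n^k$. It is a successive extension of the
$(D/Q_n)(\chi^i)$. The eigenvalues of the derivative $\nabla$ of the action are
therefore bounded independently of $k$. So there is an $m\geq n$ such that the
series $\chi(g)^\nabla$ converges on $\Gamma_m$ for all $k$, and equals the
action of $g$ for $k=1$. For any $k$, the map $g\mapsto g\chi(g)^{-\nabla}$ is
then a unipotent representation of $\Gamma_m$ with finite image, so it is
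trivial. Thus $D/Q_n^k$ is $K$-analytic on $\Gamma_m$ for all $k$. After
increasing $m$, the same holds for the dual of $D$.

The coordinate vector $\xi$ of $y$ satisfies $g(\xi)=\Mat(g)^{-1}\xi$. Apply
Lemma \ref{lem:level} to the connected affinoids $X_s\cap\{|u|\leq\rho_{n'}\}$.
It shows that $\xi$ has entries in $\cO_{m-n}$, so that
$\varphi^{m-n}(y)\in D^\Gamma$. As $\varphi$ is injective on the big module and
bijective on $D^\Gamma$, we get $y\in D^\Gamma$.
\end{proof}

For a matrix $P$, we write $P_m=P\varphi(P)\cdots\varphi^{m-1}(P)$.

\begin{lem}\label{lem:frob}
Let $\mathcal M$ be a free $\varphi$-module over $\Bt_K^\ddagger$ whose matrix
$P$ satisfies $|P^{\pm1}|_\infty\leq1$. For large $s$ and all $m$ we have
$\|P_m^{\pm1}\|_{X_{s+m}}\leq2$. The map
$\spe:\mathcal M^{\varphi=1}\to(\Bt_K\otimes\mathcal M)^{\varphi=1}$ is
bijective.
\end{lem}

\begin{proof}
By Corollary \ref{cor:sp}, the norms are at most $\prod_{i>s}\rho_i^{-a}$, which
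tends to $1$ as $s\to\infty$. Fix a large $s$. Then $\varphi^m$ is a bijection
from bounded sections on $X_s$ to bounded sections on $X_{s+m}$, and it changes
norms by a factor of at most $2$. In particular a fixed vector $y$ defined on
$X_s$ has $\|y\|_{X_s}\leq2|y|_\infty$. This proves injectivity.

Given a fixed vector $y\in\Bt_K\otimes\mathcal M$, choose $y_i\in\mathcal M$
with $|\spe(y_i)-y|<2^{-i}$. Choose an increasing sequence $m_i$ such that $y_i$
and $y_{i+1}$ are bounded on $X_{s+m_i}$, and such that $\varphi(y_i)-y_i$ and
$y_{i+1}-y_i$ have norm at most $2^{-i}$ there. For $m\geq m_i$, both
$\varphi^{-m-1}(y_i)-\varphi^{-m}(y_i)$ and $\varphi^{-m}(y_{i+1}-y_i)$ then have
norm at most $2^{1-i}$ on $X_s$. So $\varphi^{-m_i}(y_i)$ converges uniformly on
$X_s$. The limit is fixed by $\varphi$ and specializes to $y$.
\end{proof}

\subsection{The module $\D_K^\ddagger(V)$}
Let $V$ be a representation of dimension $r$. Put
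$M=(\Bt^\dagger\otimes_KV)^H$ and $M_\rig=\Bt^\dagger_{\rig,K}\otimes M$. We use
two known results, both valid for every $V$.
\begin{enumerate}
\item[(M1)] The space $M$ has dimension $r$ over $\Bt_K^\dagger$ and generates
$\Bt^\dagger\otimes_KV$ (see \cite[Theorem 2.4.5]{Ke15}). In particular
$\Bt_K\otimes M=\Bt_K\otimes\D_K(V)$.
\item[(M2)] The module $M_\rig$ is generated by vectors which are
pro-$\Q_p$-analytic for $\Gamma$ (see \cite[Theorem A and \S9]{Be16}).
\end{enumerate}
Given a basis $e$ of $M$ and a thick affinoid $U$ close to $|u|=1$, let $M(U)$
be the free $\Ot(U)$-module on $e$, with the maximum norm. By (M1) the matrices
of $\Gamma$ in the basis $e$ are uniformly bounded near $|u|=1$. By (M2) the
locally $\Q_p$-analytic vectors are dense in $M(A_n)$ for $n\gg0$.

\begin{prop}\label{prop:construct}
There are a basis $e$ of $M$ and a matrix $Y\in\GL_r(\Bt_K^\ddagger)$ such that
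$d=eY$ spans an \'etale $K$-analytic $(\varphi,\Gamma)$-module over
$\B_K^\ddagger$.
\end{prop}

\begin{proof}
Fix $\eta>0$ with $4\eta<\rho_1$.

\textbf{Step 1: the basis $e$.} Take a basis of $\D_K(V)$ in which
$\Mat(\varphi)^{\pm1}$ is integral. Approximate it $p$-adically by a basis $e$
of $M$, and approximate its matrix by $P^0\in\GL_r(\B_K^\dagger)$. We can
arrange that the matrix $P$ of $\varphi$ in $e$ satisfies
$|P-P^0|_\infty<\eta$, and that $P^{\pm1}$ and $(P^0)^{\pm1}$ are integral. Fix
$n_0$ large. The estimate in the proof of Lemma \ref{lem:frob} and a telescoping
sum give
\begin{equation}\label{eq:P}
\|P_i^{\pm1}\|\leq2,\qquad\|(P_i^0)^{\pm1}\|\leq2,\qquad
\|P_i-P_i^0\|\leq2\eta\qquad\text{on }A_{n_0+i},
\end{equation}
for all $i\geq0$.

\textbf{Step 2: local bases.} Choose a tuple $e'$ of locally $\Q_p$-analytic
vectors in $M(A_{n_0})$ with $\|e'-e\|\leq\eta$. For $m$ large and
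$g\in\Gamma_m$ we have $g(e')=\Psi\big((\tau\chi(g))_\tau\big)$, where
\[
\Psi(Z)=\sum_{\mathbf k\in\mathbb N^\Sigma}e'_{\mathbf k}
\prod_{\tau\in\Sigma}(Z_\tau-1)^{k_\tau}=e\,G(Z).
\]
After increasing $m$, this series converges on the polydisc
$|Z_\tau-1|\leq|\pi|^m$ and satisfies $\|G-1\|\leq\eta$ there. Letting
$g\in\Gamma_m$ act on the coefficients, we have
$(g\Psi)(Z)=\Psi\big((\tau\chi(g)Z_\tau)_\tau\big)$. Indeed, the two sides agree
on the image of $\Gamma_m$, and this determines a power series.

Take $s$ with $C_0/R_s\leq|\pi|^m$ and $s+c\geq\max(m,n_0)$. Put $Z^*_\Id=1$ and
$Z_\tau^*=\ell_\tau/t_\tau$ for $\tau\in\Sigma'$. Then
$\|Z^*_\tau-1\|_{X_s}\leq|\pi|^m$. For $n=n_0+i\geq s+c$, put
$\Psi_n=\varphi^i(\Psi)$ and $G_n=\varphi^i(G)$. The tuple
\[
d_n=\Psi_n(Z^*)=eP_iG_n(Z^*)
\]
is a basis of $M(U_{s,n})$. Since $g(t_\tau)=\tau\chi(g)t_\tau$, the matrix of
$g\in\Gamma_m$ in this basis is
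\begin{equation}\label{eq:cocycle}
G_n(Z^*)^{-1}\,G_n\big(\chi(g),\,(g(\ell_\tau)/t_\tau)_{\tau\in\Sigma'}\big).
\end{equation}
This is $K$-analytic near $g=1$, because $g\mapsto g(\ell_\tau)$ is.

\textbf{Step 3: gluing.} Let $n'\in\{n,n+1\}$. The image of $\ell_\tau$ modulo
$Q_{n'}^k$ lies in $E\otimes_KK_{n'}[t_K]/t_K^k$. So for $g\in\Gamma_{n'}$, the
image of $g(\ell_\tau)-\ell_\tau$ is a polynomial in $\chi(g)$ with nilpotent
coefficients. Both $G_n$ and $G_n^{-1}$ converge on the polydisc, and $n'\geq
m$. It follows that \eqref{eq:cocycle} and its inverse are $K$-analytic on all
of $\Gamma_{n'}$ modulo $Q_{n'}^k$.

Let $U\subset U_{s,n}$ be thick, connected and $\Gamma$-stable, and suppose that
it contains the roots of $Q_{n'}$. Applying Lemma \ref{lem:level} to coordinates
in the basis $d_n$, we find that the $\cO(U)$-span of $d_n$ is
\[
\mathcal D(U)=\{y\in M(U):\ y\bmod Q_{n'}^k\text{ is $K$-analytic on }
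\Gamma_{n'}\text{ for all }k\}.
\]
This description does not involve $d_n$. Taking $U=U_{s,n}\cap U_{s,n+1}$, it
shows that the spans of the $d_n$ glue to a vector bundle $\mathcal D$ on $X_s$.
It also shows that $\mathcal D$ is stable under $\Gamma$. Since
$\varphi(Q_n)=Q_{n+1}$, it shows that $\varphi$ maps $\mathcal D(U_{s,n})$ into
$\mathcal D(U_{s+1,n+1})$.

\textbf{Step 4: a bounded basis.} We have
$M(U_{s,n})=\Ot(U_{s,n})\otimes\mathcal D(U_{s,n})$. The projections
$\pr\otimes1$ agree on overlaps, so $d=(\pr\otimes1)(e)$ is a tuple of global
sections of $\mathcal D$. On $U_{s,n}$, the bundle $\mathcal D$ has the basis
$d_n(P_i^0)^{-1}=eY_n$, where $Y_n=P_iG_n(Z^*)(P_i^0)^{-1}$. By \eqref{eq:P} we
have $\|Y_n-1\|\leq4\eta$. Therefore $d=eY$, where
\[
Y|_{U_{s,n}}=Y_n\,\pr(Y_n^{-1}),\qquad\|Y-1\|_{X_s}\leq4\eta/\rho_1<1.
\]
So $d$ is a basis of $\mathcal D$. In this basis the matrices of $\varphi$ and
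$g$ are $Y^{-1}P\varphi(Y)$ and $Y^{-1}\Mat_e(g)g(Y)$. They are uniformly
bounded, and their entries lie in $\cO(X_{s+1})$ by Step 3. The first formula
shows that the module is \'etale. It is $K$-analytic by Step 2, since $d$ and
$d_n$ differ by a matrix over $\cO(U_{s,n})$.
\end{proof}

\begin{thm}\label{thm:equiv}
The functor $D\mapsto\B_K\otimes_\spe D$ is a tensor equivalence from \'etale
$K$-analytic $(\varphi,\Gamma)$-modules over $\B_K^\ddagger$ to \'etale
$(\varphi,\Gamma)$-modules over $\B_K$. If $\D_K^\ddagger(V)$ corresponds to
$\D_K(V)$, there is a natural equivariant isomorphism
\begin{equation}\label{eq:comp}
\Bt_K^\ddagger\otimes\D_K^\ddagger(V)\cong\Bt_K^\ddagger\otimes M.
\end{equation}
\end{thm}

\begin{proof}
Let $D$ be \'etale and $K$-analytic. Lemmas \ref{lem:descent} and \ref{lem:frob}
give
\[
D^{\varphi=1,\Gamma}=(\Bt_K^\ddagger\otimes D)^{\varphi=1,\Gamma}\cong
(\Bt_K\otimes D)^{\varphi=1,\Gamma}.
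\]
This bijection factors through the subspace
$(\B_K\otimes D)^{\varphi=1,\Gamma}$ of the right hand side. Applied to internal
Homs, this proves full faithfulness.

Every \'etale module over $\B_K$ is of the form $\D_K(V)$ \cite[\S1]{KR09}. The
module $D$ of Proposition \ref{prop:construct} satisfies
$\Bt_K\otimes D\cong\Bt_K\otimes\D_K(V)$. The representation attached to an
\'etale module is obtained by extending scalars to $W(\C_p^\flat)$ and taking
$\varphi$-invariants. So the representation attached to $\B_K\otimes D$ is $V$.
Finally, by Lemma \ref{lem:frob}, the identity of $\Bt_K\otimes\D_K(V)$ lifts
uniquely to an isomorphism \eqref{eq:comp}.
\end{proof}

\subsection{Filling in the holes}
For $S\subset\Sigma'$, define $X_s^S$ and $\B_K^{\ddagger,S}$ by imposing
$|\ell_\tau|\geq R_s$ only for $\tau\in S$. Thus
$\B_K^{\ddagger,\emptyset}=\B_K^\dagger$.

\begin{thm}\label{thm:holes}
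\'Etale $K$-analytic $(\varphi,\Gamma)$-modules over $\B_K^{\ddagger,S}$ are
equivalent, through $\spe$, to the representations $V$ for which
$\C_p\otimes_{K,\tau}V$ is trivial for all $\tau\in\Sigma'\setminus S$.
\end{thm}

\begin{proof}
Proposition \ref{prop:schwarz}, Corollary \ref{cor:sp} and Lemmas
\ref{lem:descent} and \ref{lem:frob} hold for $X_s^S$ with the same proofs. So
the functor is fully faithful, and \eqref{eq:comp} holds for the modules in
question. It remains to find the essential image.

Let $\nabla_\tau$ be the derivative of the $\Gamma$-action in the direction
$\tau$, and let
$W_\tau=M(A_{\tau,n})/t_\tau=(\C_p\otimes_{K,\tau}V)^H$. On $W_\tau^\la$, the
operator $\nabla_\tau$ is linear over
$(E\otimes_{\tau,K}\widehat K_\infty)^\la$. It vanishes if and only if
$\C_p\otimes_{K,\tau}V$ is trivial. These facts are \cite[Proposition
2.10]{Be16} and \cite[Theorem 2.3 and Proposition 3.6]{Po20}, applied to $V$
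with $K$ acting through $\tau$.

Suppose that $V$ comes from $\B_K^{\ddagger,S}$, and let
$\tau\in\Sigma'\setminus S$. By Lemma \ref{lem:geom}(2), the zeros of $t_\tau$
on $\widetilde A_{\tau,n}$ lie over $X_s^S$. So a basis of the module
specializes to a locally analytic basis of $W_\tau$ killed by $\nabla_\tau$.
Hence $\nabla_\tau=0$ on $W_\tau^\la$.

Conversely, suppose that this holds for all $\tau\in\Sigma'\setminus S$. By
Lemma \ref{lem:periods}(3), $\nabla_\tau$ then maps $M(A_{n_0})^\la$ into
$t_\tau M(A_{n_0})^\la$. Here we use that multiplication by the eigenvector
$t_\tau$ is a closed embedding. We have
$(\nabla_\tau-k)(t_\tau^ky)=t_\tau^k\nabla_\tau y$, and $\nabla_\sigma t_\tau=0$
for $\sigma\neq\tau$. By induction, the coefficient
$e'_{\mathbf k}=\prod_\tau\binom{\nabla_\tau}{k_\tau}e'$ of $\Psi$ is divisible
by $\prod_{\tau\in\Sigma'\setminus S}t_\tau^{k_\tau}$. So every term of the
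series $\Psi_n(Z^*)$ extends to $X_s^S\cap A_n$. Restriction from this affinoid
to $U_{s,n}$ is an isometry, by Lemma \ref{lem:geom}(2). The series therefore
converges there with the same bounds, and the proof of Proposition
\ref{prop:construct} works over $X_s^S$.
\end{proof}

\section{The extended dictionary}\label{sec:dict}

\subsection{The modules $\D_{*,K}$}
Following \cite[\S3]{Po20}, put
\[
\D^+_{\dif,K}(V)=\varprojlim_k\big((\B_\dR^+/t_K^k\otimes_KV)^H\big)^{K\text{-}\la}.
\]
For a $K$-analytic module $D$ over $\B_K^\ddagger$ and $n\gg0$, put
$\D^+_{\dif,K}(D)=\varprojlim_kK_\infty\otimes_{K_n}D/Q_n^k$. The choices of $n$
are identified by $\varphi$. In both cases we set
\[
\D_{\Sen,K}=\D^+_{\dif,K}/t_K,\qquad\D_{\dif,K}=\D^+_{\dif,K}[1/t_K],\qquad
\D_{\dR,K}=\D_{\dif,K}^\Gamma.
\]
Thus $\D_{\dR,K}(V)=(\B_\dR\otimes_KV)^{G_K}$. We also put
\begin{align*}
\D_{\cris,K}(V)&=(\B_\cris\otimes_{K_0}V)^{G_K},&
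\D_{\cris,K}(D)&=(\B^\ddagger_{\temp,K}[1/t_K]\otimes D)^\Gamma,\\
\D_{\st,K}(V)&=(\B_\st\otimes_{K_0}V)^{G_K},&
\D_{\st,K}(D)&=(\B^\ddagger_{\temp,K}[1/t_K,\log u]\otimes D)^\Gamma.
\end{align*}
Here $\log u$ is a variable, with $g(\log u)=\log u+\log(g(u)/u)$ and
$\varphi(\log u)=q\log u+\log(1+\pi u^{1-q})$. For $K$-analytic $V$, the spaces
on the left are those of \cite{Po20}; see \cite[Lemma 3.8]{Po20}, and Remark
\ref{rem:porat} for general $V$.

The next result removes the singularities of tempered invariants.

\begin{prop}\label{prop:remove}
Let $\mathcal M$ be a $(\varphi,\Gamma)$-module over $\Bt^\dagger_{\rig,K}$,
with a basis $e$ in which $P=\Mat(\varphi)$ and $P^{-1}$ are bounded.

1. An element of $\mathcal M[1/t']$ which lies in a finite dimensional
$\varphi$-stable $E$-subspace has tempered coordinates.

2. Suppose that $Y\in\GL_r(\Bt_K^\ddagger)$ and that $eY$ spans a $K$-analytic
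$(\varphi,\Gamma)$-module $D$ over $\B^\ddagger_{\temp,K}$. Then
$D^\Gamma=\mathcal M[1/t']^\Gamma$.
\end{prop}

\begin{proof}
Since $1/t'$ is bounded on $X_s$, we may assume in (1) that the subspace lies in
$\mathcal M$. If $e\xi$ is a basis of it, then $P\varphi(\xi)=\xi\Phi$ for an
invertible matrix $\Phi$ over $E$. Hence $\|\xi\|_{A_{n+1}}\leq C\|\xi\|_{A_n}$,
which proves (1). Together with Lemma \ref{lem:descent}, this gives
$\mathcal M[1/t']^\Gamma\subset D^\Gamma$.

Now let $e\xi$ be a basis of $D^\Gamma$, with $\xi$ tempered on $X_s$ and
$P\varphi(\xi)=\xi\Phi$. Fix a large $n\geq s+c$. The matrix
$\xi_m=P_m^{-1}\xi\Phi^m$ is defined on $U_{s,n+m}$. Its norm there is $O(C^m)$,
for a constant $C$ independent of $n$. For $i\leq m$, its restriction to
$U_{s+i,n+m}$ is $\varphi^i(\xi_{m-i})$.

Let $z\in\widetilde U_{s,n+m}$, and let $i\leq m$ be maximal with
$z_0\in X_{s+i}$. Then $|\xi_m(z)|=O(C^{m-i})$. All the numbers
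$|\varphi^m(t_\tau)(z)|$ are bounded independently of $m$. If $i<m$, one of them,
with $\tau\in\Sigma'$, is less than $|\pi|^mR_{s+i+1}=|\pi|^{m-i}R_{s+1}$. So
$|\varphi^m(t')(z)|=O(|\pi|^{m-i})$. Choose $h$ with $C|\pi|^h\leq1$. Then
$\zeta_m=\varphi^m(t')^h\xi_m$ is bounded on $U_{s,n+m}$, independently of $m$.

By Proposition \ref{prop:schwarz}, $\zeta_m-\zeta_m^\hol$ has norm $O(|\pi|^m)$
on $U_{s+m,n+m}$. On that affinoid $\zeta_m=\varphi^m(t'^h\xi)$. Applying
$\varphi^{-m}$, we see that $t'^h\xi|_{U_{s,n}}$ is a uniform limit of matrices
over $\Ot(A_n)$. This ring is closed in $\Ot(U_{s,n})$, so $t'^h\xi$ extends to
$A_n$. As $h$ does not depend on $n$, the entries of $t'^h\xi$ lie in
$\Bt^\dagger_{\rig,K}$.
\end{proof}

\begin{thm}\label{thm:dict}
For every representation $V$ of $G_K$ and every
$*\in\{\Sen,\dif,\dR,\cris,\st\}$, the isomorphism \eqref{eq:comp} induces
$\D_{*,K}(V)\cong\D_{*,K}(\D_K^\ddagger(V))$. This respects $\Gamma$, $\varphi$,
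the monodromy operator and the $t_K$-adic filtration, wherever they are defined.
\end{thm}

\begin{proof}
Put $D=\D_K^\ddagger(V)$. By \eqref{eq:iota} and \eqref{eq:comp}, a basis of $D$
gives a locally $K$-analytic basis of $(\B_\dR^+/t_K^k\otimes_KV)^H$. A vector
is then locally $K$-analytic if and only if its coordinates are, that is, if and
only if they lie in $E\otimes_KK_\infty[t_K]/t_K^k$. This identifies the two
modules $\D^+_{\dif,K}$, and settles the cases $\Sen$, $\dif$ and $\dR$.

By \cite[Proposition 3.4]{Be02}, in the form of \cite[Lemma 5.6]{Po20}, every
$V$ satisfies
$(\B_\st^+\otimes_{K_0}V)^{G_K}=(\Bt^\dagger_\rig[\log u]\otimes_KV)^{G_K}$. We
apply this to the Tate twists of $V$, and use (M1) and Lemma
\ref{lem:periods}(2). This gives
\[
\D_{\st,K}(V)=M_\rig[1/t_Kt',\log u]^\Gamma.
\]
The elements $t_K^{-i}(\log u)^a$ with $0\leq a\leq i$ span a $K$-analytic
module $L_i$ over the Robba ring. The matrices of $\Gamma$ on $L_i$ are
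tempered, and $\Mat(\varphi)^{\pm1}$ is bounded. Apply Proposition
\ref{prop:remove} to $M_\rig\otimes L_i$ and take the union over $i$. This
settles the case $\st$. The monodromy operator is a nonzero multiple of
$d/d\log u$, and taking its kernel settles the case $\cris$.
\end{proof}

\subsection{The other Hodge filtrations}
For $\tau\in\Sigma$ with $p_\tau=p^j$, the map $\varphi_p^{-j}$ embeds
$\D_{\st,K}(V)$ in $\B_\dR\otimes_{K,\tau}V$. Let $\Fil_\tau^\bullet$ be the
induced filtration. These filtrations, together with $\varphi$ and the monodromy
operator, determine Fontaine's filtered module $\D_\st(V)$.

Fix a basis of $\D_K^\ddagger(V)$ and a large $s$. For $\tau\in\Sigma'$ let
\[
\Omega_{\tau,n}=\{z\in A_{\tau,n}(\C_p):|\ell_\tau(z)|=R_s\}
\]
be the rim of $\mathcal H_{\tau,n}$. By Lemma \ref{lem:geom}(2), it lies in $X_s$
and contains no zero of $t_K$. So the coordinates of an element of
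$\D_{\st,K}(\D_K^\ddagger(V))$ can be evaluated on it.

\begin{prop}\label{prop:fil}
Let $\tau\in\Sigma'$. An element $y\in\D_{\st,K}(V)$ lies in $\Fil^i_\tau$ if and
only if
\[
\sup_{z\in\Omega_{\tau,n}}|\varphi^n(y)(z)|=O(|\pi|^{ni})\qquad(n\to\infty).
\]
\end{prop}

\begin{proof}
Let $y\neq0$, and let $i$ be maximal with $y\in\Fil^i_\tau$. We show that the
supremum lies between two positive multiples of $|\pi|^{ni}$. Fix a large $n$,
and put
$\mathcal Z_m=\{z\in\widetilde A_{\tau,n}:|t_\tau(z)|=|\pi|^mR_s\}$. Then
$z\in\mathcal Z_m$ if and only if $z_m\in\Omega_{\tau,n+m}$. The matrices
$Y^{\pm1}$ and $P_m^{\pm1}$ of \S\ref{sec:modules} are uniformly bounded. So, up
to bounded factors, $|\varphi^{n+m}(y)(z_m)|$ is the norm of $\varphi^n(y)(z)$
in the basis $e$.

Let $W=\{|P_{\tau,n}|\leq\eta\}$, with $\eta<|\pi|$ close to $|\pi|$. This is a
thick affinoid on which $\log u$ is analytic. Since
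$|y_\tau-u^{p_\tau}|\leq|\pi_E|<\rho_n$, we can choose $\eta$ larger than the
supremum of $|P_{\tau,n}|$ on the zeros of $t_\tau$ in $\widetilde A_{\tau,n}$.
Then $\mathcal Z_m\subset\widetilde W$ for large $m$. Moreover $\Ot(W)$ is a
rational localization of $\Ot(A_{\tau,n})$ with the same quotients by the powers
of $t_\tau$. By Lemma \ref{lem:periods}(3) and the choice of $i$, we can write
\[
\varphi^n(y)=t_\tau^i\,h\prod_{\sigma\neq\tau}t_\sigma^{-a},
\]
with $h\in M(W)$ not divisible by $t_\tau$. The $t_\sigma$ are bounded above and
below on $\mathcal Z_m$, uniformly for large $m$. This gives the upper bound.

The ring $\Ot(W)/t_\tau=E\otimes_{\tau,K}\widehat K_\infty$ is a finite product
of closed subfields of $\C_p$. So there is a point $z^*\in\widetilde W$ with
$t_\tau(z^*)=0$ and $h(z^*)\neq0$. We have $|\ell_\tau(z_m^*)|\leq C_0<R_s$. By
Lemma \ref{lem:geom}(1), $\Omega_{\tau,n+m}$ has a point at distance at most
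$\rho_{s+1}$ from $z_m^*$. Extend it to a point $z^{(m)}\in\mathcal Z_m$. The
iterates of $[\pi]$ contract the disc of radius $\rho_{s+1}$ to $0$, so each
coordinate of $z^{(m)}$ tends to that of $z^*$. Hence $h(z^{(m)})\to h(z^*)$,
which gives the lower bound.
\end{proof}

\begin{rem}\label{rem:porat}
In \cite[\S3.3]{Po20} only $t_K$ is inverted in the period rings. For
non-analytic $V$ this gives a subspace of our $\D_{\st,K}(V)$, namely the
elements without poles along $t'$. By Lemma \ref{lem:periods}(3), it is the
largest subspace of $\bigcap_{\tau\in\Sigma'}\Fil^0_\tau$ stable under $\varphi$
and the monodromy operator. So it too is recovered from $\D_K^\ddagger(V)$, as is
its crystalline analogue.
\end{rem}

\section{Lubin-Tate trianguline representations}\label{sec:tri}

\subsection{Modules of rank 1}
Let $\delta:K^\times\to E^\times$ be a continuous character. Its weights
$w_\tau$ are defined by $\delta(a)=\prod_\tau\tau(a)^{w_\tau}$ for $a$ near $1$.
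Write $\sigma_\pi=\varphi$ and $\sigma_{\chi(g)}=g$, and let $e_\delta$ be a
vector with $\sigma_a(e_\delta)=\delta(a)e_\delta$. Put
\[
\kappa_\delta=\prod_{\tau\in\Sigma'}(\ell_\tau/t_\tau)^{w_\tau}\in
(\Bt_K^\ddagger)^\times,\qquad d_\delta=\kappa_\delta e_\delta.
\]
The binomial series converge on $X_s$ for large $s$, and
\[
\sigma_a(d_\delta)=\delta(a)\prod_{\tau\in\Sigma'}
\left(\frac{\ell_\tau([a](u))}{\tau(a)\ell_\tau(u)}\right)^{w_\tau}d_\delta.
\]
For $a$ near $1$, the factor equals
$a^{w_\Id}\prod_{\tau\in\Sigma'}(\ell_\tau([a](u))/\ell_\tau(u))^{w_\tau}$. So
$d_\delta$ spans a $K$-analytic module $\B_K^\ddagger(\delta)$, whose
specialization is $\B_Ke_\delta$. Let $\B^\ddagger_{\temp,K}(\delta)$ be its
extension of scalars. For $\delta=\tau\in\Sigma'$ this last module is trivial,
with invariant basis $d_\tau/\ell_\tau$.

\begin{defn}
A representation $V$ is \emph{Lubin-Tate trianguline} with parameters
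$\delta_1,\dots,\delta_r$ if $\D^\ddagger_{\temp,K}(V)$ has an increasing
$(\varphi,\Gamma)$-stable filtration with graded pieces
$\B^\ddagger_{\temp,K}(\delta_i)$.
\end{defn}

\subsection{Comparison with cyclotomic triangulations}
Cyclotomic $(\varphi,\Gamma)$-modules over the Robba ring are equivalent, as an
exact tensor category, to $(\varphi_q,\Gamma_K)$-modules over the B\'ezout
domain $\Bt^\dagger_{\rig,K}$. Both are equivalent to $G_K$-equivariant vector
bundles with $E$-action on the Fargues-Fontaine curve
\cite{Be08,Na09,KL15,FF18}. Under this equivalence $V$ corresponds to $M_\rig$.
The objects of rank $1$ are the $\Bt^\dagger_{\rig,K}e_\delta$ \cite{Na09}, and
their nonzero subobjects are generated by the $\prod_\tau t_\tau^{i_\tau}e_\delta$
with $i_\tau\geq0$ \cite[Corollary 6.2.9]{KPX14}. Thus $V$ is cyclotomic
trianguline with parameters $\delta_i$ exactly when $M_\rig$ has a filtration
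$M_1\subset\dots\subset M_r$ with
$M_i/M_{i-1}=\Bt^\dagger_{\rig,K}e_{\delta_i}$.

\begin{lem}\label{lem:surj}
If $\beta\in E$ and $0<|\beta|<1$, then $\varphi-\beta$ is surjective on
$\Bt^\dagger_{\rig,K}$.
\end{lem}

\begin{proof}
This is well known. Choose $a$ with $|\pi|^a<|\beta|$. Truncating the Laurent
series $f_b$, write $f=f^-+u^af^+$ with $f^-$ bounded and
$f^+\in\Ot(\mathbf D)$. On each closed disc, $\varphi^i(u)=O(|\pi|^i)$ and
$\varphi^i(f^+)$ is bounded. So the series
$\sum_{i\geq0}\beta^i\varphi^{-i-1}(f^-)-\sum_{i\geq0}\beta^{-i-1}
\varphi^i(u^af^+)$ converges, and it is a preimage of $f$.
\end{proof}

\begin{thm}\label{thm:tri}
Let $V$ be any representation of $G_K$.

1. If $V$ is cyclotomic trianguline with parameters $\delta_i$, then it is
Lubin-Tate trianguline with the same parameters.

2. If $V$ is Lubin-Tate trianguline with parameters $\delta_i$, then it is
cyclotomic trianguline with parameters
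$\delta_i\prod_{\tau\in\Sigma'}\tau^{n_{i,\tau}}$, for some $n_{i,\tau}\in\Z$.
\end{thm}

\begin{proof}
Put $D=\D^\ddagger_{\temp,K}(V)$ and $\epsilon_i=\delta_1\cdots\delta_i$. We
apply Proposition \ref{prop:remove} to the twist of $\bigwedge^iM_\rig$ by
$\epsilon_i^{-1}$. It shows that multiplication by $\kappa_{\epsilon_i}$ is a
bijection
\begin{equation}\label{eq:wedge}
\Big\{\omega\in\textstyle\bigwedge^iM_\rig[1/t']\text{ transforming like }
e_{\epsilon_i}\Big\}\longrightarrow
\Big\{\omega\in\textstyle\bigwedge^iD\text{ transforming like }
d_{\epsilon_i}\Big\}.
\end{equation}

For (1), fix $\tau\in\Sigma'$. By Lemma \ref{lem:surj} and d\'evissage,
$\varphi-\delta_i(\pi)\tau(\pi)^h$ is surjective on $M_{i-1}$ for large $h$. So
$t_\tau^he_{\delta_i}$ lifts to a $\varphi$-eigenvector of $M_i$. Dividing by
$t_\tau^h$, we get an eigenvector $v_i\in M_i[1/t']$ lifting $e_{\delta_i}$. It
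is tempered, by Proposition \ref{prop:remove}(1). The vector
$v_1\wedge\dots\wedge v_i$ is the basis $e_{\epsilon_i}$ of $\bigwedge^iM_i$. By
\eqref{eq:wedge},
\[
\omega_i=\kappa_{\epsilon_i}v_1\wedge\dots\wedge v_i\in\textstyle\bigwedge^iD.
\]
The same argument for the dual of $\bigwedge^rV$ shows that $\omega_r$ is a
basis of $\bigwedge^rD$.

Put $v_i'=(\pr\otimes1)(\kappa_{\delta_i}v_i)$. This lies in $D$, since $\pr$ is
uniformly bounded. As $\omega_{i-1}$ and $\omega_i$ are defined over
$\B^\ddagger_{\temp,K}$, applying $\pr$ to
$\omega_{i-1}\wedge\kappa_{\delta_i}v_i=\omega_i$ gives
$\omega_{i-1}\wedge v_i'=\omega_i$. So $v'_1\wedge\dots\wedge v'_i=\omega_i$, and
the $v_i'$ form a basis of $D$. The span of $v_1',\dots,v_i'$ is
$\{v:v\wedge\omega_i=0\}$, so it is stable. Its determinant is
$\B^\ddagger_{\temp,K}(\epsilon_i)$. This proves (1).

For (2), take a basis of $D$ adapted to the filtration and lifting the
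$d_{\delta_i}$. By \eqref{eq:wedge}, its initial exterior products come from
nonzero eigenvectors $\omega_i'\in\bigwedge^iM_\rig[1/t']$. These satisfy the
Pl\"ucker and incidence relations of a complete flag, because they do so over
$\Bt^\ddagger_{\rig,K}$. They therefore define a stable flag over the fraction
field of $\Bt^\dagger_{\rig,K}$. Its intersection with $M_\rig$ is a flag of
saturated submodules $M_i$, which is a triangulation. The vector $\omega'_i$ is
a generator of $\bigwedge^iM_i$ multiplied by integer powers of the $t_\tau$.
The power of $t_K$ is zero, because $\omega_i'$ vanishes nowhere on $X_s$. This
gives the relation between the parameters.
\end{proof}

For $K$-analytic $V$, Theorem \ref{thm:tri} and \cite{Po20,Poy23} show that our
notion of Lubin-Tate triangulinity agrees with that of \cite{FX13}.

\section{Overconvergent Hilbert modular forms}\label{sec:hilbert}

\subsection{Overconvergent Hilbert eigenforms}
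Let $F$ be totally real, let $v\mid p$, and let $K=F_v\neq\Q_p$. Let $f$ be a
point of the cuspidal Hilbert eigenvariety of \cite{AIP16}, of weight
$((k_\tau),w)$, with Galois representation $\rho_f$. We take $E$ large, and use
the normalizations of \cite[\S7.1]{Po20}:
\[
V_f=\rho_f^\vee|_{G_K}\Big(\prod_{\tau\in\Sigma}(\tau\circ\chi)^{(w-k_\tau)/2}\Big),
\qquad\alpha_v=a_v\prod_{\tau\in\Sigma}\tau(\pi)^{(k_\tau-w)/2}.
\]
Here $a_v$ is the $U_v$-eigenvalue. In non-algebraic weight, the character and
$\alpha_v$ stand for their interpolations over the eigenvariety.

The Sen weights of $V_f$ at $\tau$ are $0$ and $1-k_\tau$. There is a nonzero
period $y\in(\B_{\max}^+\otimes_{K_0}V_f)^{G_K}$ with $\varphi(y)=\alpha_vy$.
These two facts are \cite[Theorem 7.1 and Proposition 7.2]{Po20}. The second is
deduced there from \cite{KPX14,Li15}, and neither assumes analyticity.

\subsection{Lubin-Tate triangulation}

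\begin{thm}\label{thm:hilbert}
Let $k=k_\Id$, and let $i$ be maximal with $y\in\Fil^i_\Id$. Then $V_f$ is
Lubin-Tate trianguline with parameters $\delta_1=\mu_{\alpha_v}x^{-i}$ and
$\delta_1^{-1}\det V_f$. We have $i\in\{0,k-1\}$, and the following hold.
\begin{enumerate}
\item If $k\notin\Z_{\geq2}$ or $\val_\pi(\alpha_v)<k-1$, then $i=0$.
\item If $\val_\pi(\alpha_v)=k-1$ and $V_f$ is irreducible, then $i=0$.
\item If $k\in\Z_{\geq2}$ and $V_f$ is not de Rham at $\Id$, then $i=k-1$.
\item Suppose that all $k_\tau$ lie in $\Z_{\geq1}$, that $V_f$ is de Rham at
every $\tau\in\Sigma'$, and that $\val_\pi(\alpha_v)>\sum_\tau(k_\tau-1)$. Then
$V_f$ is not de Rham at $\Id$, and $i=k-1$.
\end{enumerate}
\end{thm}

\begin{proof}
The period $y$ lies in $M_\rig^\Gamma$. Let $i_\tau\geq0$ be maximal with
$y\in\Fil_\tau^{i_\tau}$. The saturation of the span of $y$ is generated by
$y\prod_\tau t_\tau^{-i_\tau}$. So $V_f$ is cyclotomic trianguline, with first
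parameter $\delta=\mu_{\alpha_v}\prod_\tau\tau^{-i_\tau}$. We apply Theorem
\ref{thm:tri}. The factors with $\tau\neq\Id$ can be dropped, because
$\B^\ddagger_{\temp,K}(\tau)$ is trivial. This gives the triangulation.

The integer $-i$ is a Sen weight of $V_f$ at $\Id$, so $i\in\{0,k-1\}$. As
$M_\rig$ is \'etale, we have
$\val_\pi\delta(\pi)=\val_\pi(\alpha_v)-\sum_\tau i_\tau\geq0$. If equality
holds, the saturated submodule is \'etale and $V_f$ is reducible. This proves (1)
and (2).

For (3) we argue as in \cite[Corollary 6.4]{Po20}. Suppose that
$k\in\Z_{\geq2}$ and $i=0$. By Theorem \ref{thm:dict}, $\D^+_{\dif,K}(V_f)$ has
a basis with $\nabla e_1=0$ and $\nabla e_2=(1-k)e_2+he_1$. Then
$\nabla(t_K^{k-1}e_2)=t_K^{k-1}he_1$. Since $k\geq2$, the series $t_K^{k-1}h$
lies in the image of $t_K\,d/dt_K$. So $\nabla$ has a full set of horizontal
sections, and $V_f$ is de Rham at $\Id$.

In (4), if $V_f$ were de Rham at $\Id$, it would be potentially semistable
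\cite{Be02}. Its Frobenius slopes would be $\val_\pi(\alpha_v)$ and
$\sum_\tau(k_\tau-1)-\val_\pi(\alpha_v)<0$. This contradicts weak admissibility,
since all jumps of the Hodge filtration are nonnegative. Now $i=k-1$ follows
from (3) if $k\geq2$, and is automatic if $k=1$.
\end{proof}

\begin{rem}
If $f$ is analytic up to a twist, then $k_\tau=1$ and $V_f$ is de Rham at $\tau$
for all $\tau\in\Sigma'$. The bound in (4) is then $k-1$, as in
\cite[Theorem 7.4]{Po20}. In the cases not covered by (1)--(4), we give no
numerical criterion for $i$. It is determined by the position of the period $y$
relative to the Hodge line at $\Id$.
\end{rem}

\end{document}
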